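\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\SL}{\operatorname{SL}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Fourfold lattice tiles and the Apollonian gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the lattice $\Z+\tau\Z$ tiles the plane with a 90-degree symmetric topological disk if and only if $\tau$ lies in the Apollonian gasket. The proof generates the boundaries of all such disks by a ternary recursion on palindromes. For polyominoes, this settles a conjecture of Levine, Pegden, and Smart (2017): every primitive, regular, hexagonal tiling of $\Z^2$ by 90-degree symmetric tiles is one of the tilings they found in the Abelian sandpile.
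\end{abstract}
\maketitle

\section{Introduction}

Identify $\R^2$ with $\C$ and $\Z^2$ with $\Z[i]$. A \emph{tile} for a lattice $L\subset\C$ is a closed topological disk $T$ whose translates $T+v$, $v\in L$, cover the plane and have disjoint interiors. We write $T+L$ for this tiling. The tile is \emph{fourfold} if it is invariant under a rotation by 90 degrees, and it is a \emph{polyomino} if it is a union of unit squares with corners in $\Z[i]$. No regularity of $\partial T$ is assumed.

A fourfold tile may be more symmetric than its tiling, as in a wall of square bricks whose rows are staggered. In this article we classify all fourfold tiles by recursively decomposing their boundaries.

\subsection{Background}
The scaling limit of the Abelian sandpile is determined by the quadratic growths of integer superharmonic functions \cite{PS}. Levine, Pegden, and Smart \cite{LPS} described these growths on $\Z^2$ by a circle packing. Let $\cB_k$ be the Apollonian packing generated by the vertical lines through $2k$ and $2k+2$ and the unit circle centered at $2k+1$, and let $\cB=\bigcup_{k\in\Z}\cB_k$. For a circle $C\in\cB$ with center $\zeta_1+i\zeta_2$ and radius $r$, set
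\[
A_C=\frac12\begin{bmatrix} r+\zeta_1&\zeta_2\\ \zeta_2&r-\zeta_1\end{bmatrix},
\qquad L_C=\{v\in\Z^2: A_Cv\in\Z^2\}.
\]
The matrices $A_C$ are the peaks of the set of growths, and the sandpile pattern attached to $C$ is $L_C$-periodic. Its fundamental domain has an extra symmetry.

\begin{prop}[{\cite[Theorem 1.3]{LPS}}]\label{prop:lps}
For every circle $C\in\cB$ there is a polyomino $T_C$ which is a fourfold tile for $L_C$.
\end{prop}

Following \cite{LPS}, a tiling by polyominoes is \emph{regular} if it has the form $T+L$ with $L\subset\Z^2$, and \emph{hexagonal} if each tile borders exactly six others. A regular tiling $\cT'$ \emph{refines} $\cT$ if every tile of $\cT$ is a union of tiles of $\cT'$. A regular tiling is \emph{primitive} if its only regular refinements are itself and the tiling by unit squares. Levine, Pegden, and Smart conjectured that their construction produces every primitive, regular, hexagonal tiling by fourfold polyominoes \cite[Conjecture 1.4]{LPS}. To our knowledge this has remained open.

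A fourfold tile for $L$ is also a tile for $iL$, so the conjecture concerns shapes with two lattice tilings. Polyominoes with one such tiling were characterized by Beauquier and Nivat \cite{BN}. Shapes with two were described by Blondin Mass\'e, Garon, and Labb\'e \cite{BGL} and by Beluhov \cite{Bel} when both tilings have four sides per tile, which excludes the hexagonal case. Fundamental domains which need not be disks are much more flexible. For example, Damasco, Frettl\"oh, and Loquias \cite{DFL} construct one with the symmetries of a square for every rectangular lattice.

\subsection{Main results}
Our first result is that the conjecture holds.

\begin{theorem}\label{thm:conjecture}
Every primitive, regular, hexagonal tiling by fourfold polyominoes is equal to $T_C+L_C+v$ for some circle $C\in\cB$ and some $v\in\Z^2$.
\end{theorem}

We deduce this from a classification which applies to all lattices and all disks. Let $\cA$ be the Apollonian packing generated by the lines $\R$ and $\R+i$ and the circle $|\tau-i/2|=1/2$. We count lines as circles. The \emph{Apollonian gasket} $\cG$ is the closure of the union of the circles of $\cA$, and a \emph{tangency point} is a point which lies on two of them.

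\begin{theorem}\label{thm:gasket}
Let $\Im\tau>0$ and $L=\Z+\tau\Z$.
\begin{enumerate}
\item $L$ has a fourfold tile if and only if $\tau\in\cG$.
\item $L$ has a polygonal fourfold tile if and only if $\tau$ lies on a circle of $\cA$.
\item If $\tau\in\cG$ is not a tangency point, then the fourfold tile is unique up to translation, and it lies in a closed disk of radius $\sqrt{(\Im\tau)/2}$.
\end{enumerate}
\end{theorem}

Thus almost every lattice has no fourfold tile. The hexagonal lattice has none, and neither does any rectangular lattice which is not square. The walls of square bricks correspond to the line $\R+i$, and they show that the radius in (3) is sharp.

At tangency points, every tile is assembled from copies of a curved square.

\begin{theorem}\label{thm:tangency}
Let $L=u(\Z+\tau\Z)$, where $u\neq0$ and $\tau$ is a tangency point with $\Im\tau>0$, and let $T$ be a fourfold tile for $L$. Then $L+iL$ is a square lattice, and it has a fourfold tile $Q$ such that $T$ is a union of tiles of $Q+(L+iL)$. If $T$ is a polyomino and $L\subset\Z[i]$, then $Q$ is a polyomino.
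\end{theorem}

\subsection{The Rauzy gasket}
For polyominoes, the recursion below acts on three words, and it replaces one of their lengths by the sum of all three. These are the linear maps of Arnoux and Rauzy \cite{AR}. They generate the Rauzy gasket, which is known to be homeomorphic to the Apollonian gasket \cite{AS}. Here one recursion produces both sets: the lengths of the words give the first and their displacements give the second. We do not use this connection in the proofs.

\section{Proof outline and comparison to previous work}

In \cite{LPS}, the tile $T_C$ is glued together from two copies of the tile of each parent circle of $C$, and a topological induction shows that the result is a disk which tiles. In his work on the $F$-lattice, Bou-Rabee \cite{BR} moved much of the corresponding induction to the boundary. He attached words to a ternary Farey tree, showed that the recursion keeps them almost palindromic, and used this to run a Euclidean algorithm along the interfaces between tiles.

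That idea is our starting point, and we keep the name \emph{boundary string} from these two papers. Our strings are triples of paths whose consecutive products are exact palindromes. The main new fact is that the recursion can be run backwards from an arbitrary fourfold tile, which turns a construction into a classification. Descents on boundary words were used for four-sided tilings in \cite{BGL,Bel}.

The second new ingredient is a sharp estimate which confines each path of a string to a disk. It shows that the curves are simple, and it survives passage to the limit. This gives a tile for every point of the gasket in the upper half-plane. The linear algebra in Sections \ref{sec:recursion} and \ref{sec:polyominoes} is a version of the known correspondence between tangent circles and lattice bases, see \cite{Sta,LPS,Koc}. We derive the identities we need.

The steps are as follows.
\begin{enumerate}
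\item Define three mutations of boundary strings and show that they act on lattices as the three maps which generate the gasket (Section \ref{sec:recursion}).
\item Show that mutated segments, and their limits, bound tiles (Section \ref{sec:construction}).
\item Extract a string from any fourfold tile and undo its mutations (Section \ref{sec:descent}).
\item When this process stops, cut the tile into curved squares and match its lattice to a circle of $\cB$ (Section \ref{sec:polyominoes}).
\end{enumerate}
Proposition \ref{prop:lps} is used only in the last step, to identify our tile with $T_C$.

\section{Boundary string recursion}\label{sec:recursion}

In this section we define the recursion and compute its action on lattices.

\subsection{Paths and strings}
A \emph{path} is a continuous map $Y:[0,1]\to\C$ up to translation and reparameterization. Precisely, we translate so that $Y(0)=0$, and we identify paths at Fr\'echet distance zero. With this distance the paths form a complete metric space (see \cite{AB}). Concatenation $YZ$, multiplication by a complex number, and the \emph{reversal}
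\[
\rev(Y)(s):=-Y(1-s)
\]
are continuous operations. We have $\rev(YZ)=\rev(Z)\rev(Y)$, and $\rev(Y)$ has the same \emph{displacement} $Y(1)-Y(0)$ as $Y$. If a lattice path is written as a word in the steps $\pm1,\pm i$, then $\rev$ is the usual reversal of words.

A path is \emph{trivial} if it is constant, and it is an \emph{arc} if it is trivial or has an injective parameterization. It is a \emph{palindrome} if $Y=\rev(Y)$. This says that the half-turn about the midpoint of its endpoints maps the path to itself, run backwards.

\begin{definition}
A boundary string is a sequence of paths $X=(X_k)_{k\in\Z}$ such that, for all $k$,
\[
X_{k+3}=iX_k\qquad\text{and}\qquad X_kX_{k+1}\text{ is a palindrome}.
\]
The type of $X_k$ is $k\bmod 3$. A root is a string in which exactly one type is nontrivial. The mutation $\mu_kX$ is obtained by replacing each $X_j$ with $j\equiv k\pmod 3$ by
\[
X_j':=\rev(X_{j-1}X_jX_{j+1}).
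\]
\end{definition}

A mutation of a string is a string, since the new consecutive products are palindromes:
\begin{equation}\label{eq:newpairs}
X_k'X_{k+1}=\rev(X_{k+1})\,(X_{k-1}X_k)\,X_{k+1},\qquad
X_{k-1}X_k'=X_{k-1}\,(X_kX_{k+1})\,\rev(X_{k-1}).
\end{equation}
For a word $\omega=k_1\cdots k_n$ in the three types, write $\mu_\omega=\mu_{k_1}\cdots\mu_{k_n}$.

Let $x_k$ be the displacement of $X_k$. There is a unique sequence of points with $p_{k+1}=p_k+x_k$ and $p_{k+3}=ip_k$, namely the one with $p_0=(x_0+x_1+x_2)/(i-1)$. We always place $X_k$ so that it runs from $p_k$ to $p_{k+1}$. Then
\[
\gamma(X):=X_0X_1\cdots X_{11}
\]
is a closed curve which is invariant under multiplication by $i$. For example, if $X$ is the root in which $X_1$ is the step $1$, then $\gamma(X)$ bounds a unit square, $\gamma(\mu_2X)$ bounds a $2\times2$ square, and $\gamma(\mu_0\mu_2X)$ bounds a $4\times4$ square with its corner cells removed.

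\subsection{Lattice vectors}
Set
\[
v_k:=p_{k+1}+p_{k+3},\qquad d_k:=x_{k-1}+x_{k+1}.
\]
The half-turn $z\mapsto v_k-z$ reverses the palindrome $X_{k+1}X_{k+2}$. Using $p_{k+3}=ip_k$, we find
\begin{equation}\label{eq:linear}
\begin{gathered}
v_{k+3}=iv_k,\qquad v_{k-2}+v_{k+2}=v_k,\\
d_k=v_{k-1}-v_{k-2},\qquad v_k=d_{k-2}+d_{k-1},\qquad d_{k+1}=d_{k-1}+id_k.
\end{gathered}
\end{equation}
Hence all $v_k$ and $d_k$ are linear functions of $\bv=\bv(X):=(v_2,v_0)^T$. We write
\[
L(X):=\Z v_0+\Z v_2,\qquad \tau(X):=v_2/v_0.
\]
Shifting the indices of $X$ by two preserves $\gamma(X)$ and $L(X)$, and it multiplies $\bv$ by
\[
S:=\begin{bmatrix}1&-1\\1&0\end{bmatrix},\qquad S^3=-I.
\]
Define the following Hermitian forms in $\bv$:
\[
a:=\Im(\bar v_kv_{k+2}),\qquad c_k:=|v_k|^2-a,\qquad b:=\tfrac12(a-c_0-c_1-c_2).
\]
By \eqref{eq:linear}, the first expression is unchanged when $k$ increases by two or by three, so it does not depend on $k$. Also $c_{k+3}=c_k$.

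The next two lemmas involve only displacements. They hold for every $(x_0,x_1,x_2)\in\C^3$, and hence for every $\bv\in\C^2$.

\begin{lemma}\label{lem:forms}
For all $k$,
\[
|d_k|^2=c_{k-1}+c_{k+1},\qquad \bar d_kd_{k+1}=b+ic_{k+2},\qquad b^2=c_0c_1+c_1c_2+c_2c_0.
\]
\end{lemma}
\begin{proof}
For the first identity, expand $|d_k|^2=|v_{k-1}+iv_{k+1}|^2$. The real part of the second follows by expanding $|v_{k+2}|^2=|d_k+d_{k+1}|^2$, and its imaginary part by expanding $|d_{k+2}|^2=|d_k+id_{k+1}|^2$. Taking absolute values in the second identity gives the third.
\end{proof}

\begin{lemma}\label{lem:mutation}
The mutation $\mu_k$ multiplies $\bv$ by a matrix $N_k\in\SL_2(\Z[i])$, where
\[
N_1=\begin{bmatrix}1+i&1\\1&1-i\end{bmatrix},\qquad N_{k+2}=S^{-1}N_kS.
\]
If primes denote the values after this mutation, then
\begin{equation}\label{eq:descartes}
c_{k\pm1}'=c_{k\pm1},\qquad c_k'=a=c_k+|d_k|^2+2b,\qquad b'=b+|d_k|^2.
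\end{equation}
\end{lemma}
\begin{proof}
We have $x_k'=x_k+d_k$, so $d_k'=d_k$ and $d_{k\pm1}'=d_{k\pm1}+d_k$. For $k=1$, this says that $d_1=v_0+iv_2$ is fixed and that $v_2'=v_2+d_1$, which gives $N_1$. The other matrices are obtained by shifting indices.

Both $\bar d_{k-1}d_k$ and $\bar d_kd_{k+1}$ increase by $|d_k|^2$. By Lemma \ref{lem:forms}, this gives $b'$ and $c'_{k\pm1}$. Finally, $c_k'+c_{k+2}=|d_{k+1}'|^2=|v_{k+2}|^2=a+c_{k+2}$.
\end{proof}

\subsection{The gasket}
At $\bv=(\tau,1)^T$ the forms are
\[
a=\Im\tau,\quad c_0=1-\Im\tau,\quad c_1=|\tau-1|^2-\Im\tau,\quad c_2=|\tau|^2-\Im\tau,\quad b=\tfrac14-|\tau-\tfrac12-i|^2.
\]
So $F_k:=\{c_k=0\}$, $k=0,1,2$, are the Ford circles at $\infty$, $1$, and $0$. The set
\[
\Delta:=\{b,c_0,c_1,c_2\geq0\}
\]
is the closed curvilinear triangle between them, with corners $i$, $1+i$, and $(1+i)/2$.

We call $\bv$, or a string with this vector, \emph{admissible} if $\bv\ne0$ and $b,c_0,c_1,c_2\geq0$. Equivalently, $v_2/v_0\in\Delta$. In this case $a>0$, since otherwise every $c_k$, and hence every $v_k$, would vanish. By \eqref{eq:descartes}, mutations preserve admissibility.

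We use some standard facts about Apollonian packings, see \cite{GLMWY,MU}. A packing is generated by any three of its mutually tangent circles, and $\SL_2(\Z)$ preserves $\cA$. The complement of the open Ford disks in the upper half-plane is the union of the $\SL_2(\Z)$-images of $\Delta$. Distinct images meet only at corners, and the stabilizer of $\Delta$ is generated by $S$. Removing the inscribed open disk from $\Delta$ leaves three triangles. If this is repeated, the diameters of the triangles tend to zero, and the set which remains is $\cG\cap\Delta$.

Let matrices act on $\tau$ by M\"obius transformations, and write $N_\omega=N_{k_1}\cdots N_{k_n}$.

\begin{lemma}\label{lem:gasket}
Each $N_k$ preserves $\cA$. The sets $N_\omega\Delta$ with $|\omega|=n$ are the triangles which remain after $n$ rounds of removal.
\end{lemma}
\begin{proof}
The circle $F_*:=\{a=4b\}$ has center $\frac12+\frac78i$ and radius $\frac18$, so it is inscribed in $\Delta$. From \eqref{eq:descartes} we get $a'-4b'=c_k$. Hence $N_k$ preserves $F_{k\pm1}$, maps the real line to $F_k$, and maps $F_k$ to $F_*$. In particular, it preserves $\cA$. Of the two triangles bounded by $F_0,F_1,F_2$, the triangle $\Delta$ is the one not containing the real line. So $N_k\Delta$ is the triangle bounded by $F_{k-1},F_*,F_{k+1}$ which does not contain $F_k$. This is the case $n=1$, and the general case follows by induction.
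\end{proof}

The sides of $\Delta$ come from walls of bricks. Let $X_0$ be trivial, and let $X_1$ and $X_2$ be segments with displacements $(1-s)w$ and $sw$, where $0\leq s\leq1$ and $w\neq0$. This is a string with $iv_0=w$ and $d_1=sw$. Therefore
\begin{equation}\label{eq:flat}
\bv=-iw\,(s+i,1)^T,\qquad (c_0,c_1,c_2)=|w|^2\,(0,(1-s)^2,s^2).
\end{equation}
We call these strings and their shifts \emph{flat}. Their values of $\tau$ fill $\partial\Delta$. Since $\bv$ depends only on displacements, the case $s=0$ also describes roots. A root of type $k$ with displacement $w\neq0$ is admissible, it has $c_k=|w|^2$ and $c_{k\pm1}=0$, and its $\tau$ is a corner of $\Delta$.

\section{Constructing tiles}\label{sec:construction}

In this section we build a fourfold tile for every point of $\cG\cap\Delta$. We first check that it is enough to produce a simple curve.

\begin{lemma}\label{lem:tiling}
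If $X$ is admissible and $\gamma(X)$ is a simple closed curve, then $\gamma(X)$ is counterclockwise and bounds a fourfold tile for $L(X)$.
\end{lemma}
\begin{proof}
The curve consists of the six sides $e_k=X_{k+1}X_{k+2}$, $k=0,2,\dots,10$. Since $e_{k+6}=-e_k$ and $z\mapsto v_k-z$ reverses $e_k$, the side $e_{k+6}$ is $e_k-v_k$ run backwards. The same relation holds for the straight hexagon $H$ with vertices $p_1,p_3,\dots,p_{11}$, whose signed area is $\Im(\bar v_0v_2)=a$.

Take $z$ outside the closed, nowhere dense union of the $L(X)$-translates of $\gamma(X)$ and $H$. Sum the winding numbers about $z$ of the translates of $\gamma(X)$. Replacing a pair of opposite sides by their chords adds one closed curve and subtracts a lattice translate of it, so it does not change the sum. For $H$ the sum does not depend on $z$, because the translated sides cancel in pairs. Integrating over a fundamental domain, which has area $a$, shows that the sum is $1$.

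Thus $\gamma(X)$ is counterclockwise and each such $z$ lies inside exactly one translate. These points are dense, so the translates tile.
\end{proof}

\subsection{Round strings}
The \emph{pivot} of a path from $p$ to $q$ is the point $(q+ip)/(1+i)$, about which a clockwise quarter-turn takes $p$ to $q$. The pivot of $X_k$ is $o_k:=v_k/(1+i)$.

\begin{definition}
A string is round if it is admissible and each $X_k$ lies in the closed disk $D_k$ with center $o_k$ and radius $\sqrt{c_k/2}$.
\end{definition}

Flat strings are round by \eqref{eq:flat}. In a round string, $X_k$ is trivial whenever $c_k=0$.

\begin{lemma}\label{lem:round}
If $X$ is round, then $|z|\leq\sqrt{a/2}$ on $\gamma(X)$, and each $\mu_kX$ is round.
\end{lemma}
\begin{proof}
Let $z$ lie on $X_{m+1}X_{m+2}$. Then so does $v_m-z$, and hence $v_m-z\in D_j$ for some $j\in\{m+1,m+2\}$. By \eqref{eq:linear},
\[
(1+i)(v_m-o_{m+1})=d_{m+1},\qquad (1+i)(v_m-o_{m+2})=-id_{m+2}.
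\]
It follows that $\sqrt2\,|z|\leq|d_j|+\sqrt{c_j}$. By Lemma \ref{lem:forms},
\[
(|d_j|+\sqrt{c_j})^2=c_0+c_1+c_2+2\sqrt{c_j(c_{j-1}+c_{j+1})}\leq c_0+c_1+c_2+2b=a.
\]
This proves the first claim.

The path $X_{k-1}X_kX_{k+1}$ runs from $p_{k-1}$ to $ip_{k-1}$. Its negative, run backwards, is a copy of $X_k'$ with pivot $0$. So $X_k'$ stays within $\sqrt{a/2}$ of its pivot, and $c_k'=a$. The other paths and their values of $c$ are unchanged.
\end{proof}

We next show that these disks keep nonconsecutive paths apart.

\begin{lemma}\label{lem:separation}
Let $X$ be round.
\begin{enumerate}
\item If $2\leq l-j\leq6$, then $D_j$ and $D_l$ share at most one point. They are disjoint unless $X_m$ is trivial for all $j<m<l$.
\item Let $h$ be the half-turn $z\mapsto v_j-z$ or the half-turn $z\mapsto v_{j-3}-z$. Then $D_j$ and $h(D_j)$ share at most one point. They are disjoint unless both types other than $j$ are trivial.
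\end{enumerate}
\end{lemma}
\begin{proof}
We have $c_j\leq a$, and equality forces $c_{j\pm1}=0$. If $j,l,m$ are the three types, then
\[
(\sqrt{c_j}+\sqrt{c_l})^2\leq c_j+c_l+2b=a-c_m.
\]
For (1) we must compare $|v_l-v_j|$ with $\sqrt{c_j}+\sqrt{c_l}$. By \eqref{eq:linear},
\[
\begin{array}{c|ccccc}
l-j&2&3&4&5&6\\ \hline
|v_l-v_j|^2&a+c_{j+1}&2(a+c_j)&\geq2a&\geq3a&4(a+c_j)\\
(\sqrt{c_j}+\sqrt{c_l})^2&\leq a-c_{j+1}&4c_j&\leq a&\leq a&4c_j.
\end{array}
\]
For $l-j=4$ and $5$ we used the parallelogram law, together with $v_j+v_{j+4}=v_{j+2}$ and $v_j+v_{j+5}=d_{j+1}$. In each column the upper entry is at least the lower one. Equality requires either $l-j=2$ and $c_{j+1}=0$, or $l-j=3$ and $c_{j+1}=c_{j+2}=0$.

For (2), note that $2o_j=(1-i)v_j$ and $v_{j-3}=-iv_j$. So in both cases
\[
|o_j-h(o_j)|^2=|v_j|^2=a+c_j\geq2c_j,
\]
and $2c_j$ is the square of the sum of the radii. Equality forces $c_{j\pm1}=0$.
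\end{proof}

\subsection{Simple curves}
We measure the loops of a path $Y$ by
\[
\lambda(Y):=\sup\{|Y(r)-Y(s)|: s\leq r\leq t,\ Y(s)=Y(t)\}.
\]
This is at most the diameter of $Y$, it is invariant under reversal, and it vanishes exactly when $Y$ is an arc. Suppose that in $Y=Y_1Y_2Y_3$ the factors $Y_1$ and $Y_3$ are disjoint, or that $Y_2$ is trivial and they share only one point. Then
\begin{equation}\label{eq:glue}
\lambda(Y)\leq\max\{\lambda(Y_1Y_2),\lambda(Y_2Y_3)\}.
\end{equation}
Indeed, in the first case no loop starts in $Y_1$ and ends in $Y_3$. In the second case such a loop is based at the junction, and it splits there into two loops with the same base point.

For a string, set $\lambda(X):=\max_k\lambda(X_kX_{k+1})$.

\begin{lemma}\label{lem:simple}
Let $X$ be round. Then $\lambda(\mu_kX)\leq\lambda(X)$ for all $k$. If $\lambda(X)=0$, then $\gamma(X)$ is a simple closed curve.
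\end{lemma}
\begin{proof}
Lemma \ref{lem:separation}(1) and \eqref{eq:glue} give $\lambda(X_{k-1}X_kX_{k+1})\leq\lambda(X)$. Now consider the two factorizations in \eqref{eq:newpairs}. In the first, the outer factors are $X_{k+1}$ and its image under $z\mapsto v_{k-2}-z$. In the second, they are $X_{k-1}$ and its image under $z\mapsto v_{k-1}-z$. By Lemma \ref{lem:separation}(2), we may apply \eqref{eq:glue} to both. Deleting an outer factor leaves $X_{k-1}X_kX_{k+1}$ or its reversal. Since $X_{k+1}X_{k+2}$ is unchanged, the first claim follows.

Suppose $\lambda(X)=0$, and parameterize $\gamma(X)$ without pauses. Any two parameter values belong to paths $X_j$ and $X_l$ with $0\leq l-j\leq6$. Suppose they have the same image. If $l-j\leq1$, they are equal because $X_jX_{j+1}$ is an arc. Otherwise, by Lemma \ref{lem:separation}(1), the paths in between are trivial and the image is the junction of the arcs $X_j$ and $X_l$. So they are equal in this case too.
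\end{proof}

\begin{prop}\label{prop:existence}
For every $\tau\in\cG\cap\Delta$ there is a round string $X$ with $\tau(X)=\tau$ such that $\gamma(X)$ bounds a fourfold tile for $L(X)$. If $\tau$ lies on a circle of $\cA$, the tile may be taken to be a polygon.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:tiling} and \ref{lem:simple}, it suffices to find a round string with $\tau(X)=\tau$ and $\lambda(X)=0$.

\emph{Step 1: Points on circles.}
If $\tau$ lies on a circle, then Lemma \ref{lem:gasket} gives $\tau=N_\omega\tau'$ with $\tau'\in\partial\Delta$. Take a flat string $Y$ with $\tau(Y)=\tau'$. It is round and $\lambda(Y)=0$. By Lemmas \ref{lem:round} and \ref{lem:simple}, the same holds for the polygonal string $X=\mu_\omega Y$.

\emph{Step 2: The remaining points have shrinking ancestors.}
Suppose $\tau$ lies on no circle. Choose $k_1,k_2,\dots$ with $\tau\in N_{k_1}\cdots N_{k_n}\Delta$ for all $n$. Put $\bv^{(0)}=(\tau,1)^T$ and $\bv^{(n)}=N_{k_n}^{-1}\bv^{(n-1)}$. These vectors are admissible. By \eqref{eq:descartes}, each $c_k^{(n)}$ is nonincreasing in $n$, and
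\[
\sum_n|d_{k_n}^{(n)}|^2\leq c_0^{(0)}+c_1^{(0)}+c_2^{(0)}.
\]
If $k_n$ were eventually equal to $k$, then $d_k^{(n)}$ would be eventually constant, hence zero. Then $c_{k\pm1}^{(n)}=0$ and $\tau$ would be a tangency point. So at least two types occur infinitely often. For each such type $k$ we have $c_{k-1}^{(n)}+c_{k+1}^{(n)}\to0$. Thus all $c_k^{(n)}$ tend to zero, and $a^{(n)}\to0$ by Lemma \ref{lem:forms}.

\emph{Step 3: Passing to the limit.}
For each $N$, let $Y^{N,N}$ be a flat string and set $Y^{N,n-1}=\mu_{k_n}Y^{N,n}$ for $1\leq n\leq N$. Scale these round strings so that $v_0(Y^{N,0})=1$. The triangles $N_{k_1}\cdots N_{k_N}\Delta$ shrink to $\tau$. Hence $\bv(Y^{N,n})\to\bv^{(n)}$ as $N\to\infty$, first for $n=0$ and then for every $n$.

Fix $n\leq m$. Each path of $Y^{N,n}$ is a concatenation of at most $3^{m-n}$ paths congruent to those of $Y^{N,m}$. By roundness, these have diameter at most $2\sqrt{a^{(m)}}$ when $N$ is large. So the path is within $2\sqrt{a^{(m)}}$ of a polygonal path with at most $3^{m-n}$ segments of bounded length. Since $a^{(m)}\to0$, the sequence $(Y^{N,n}_k)_N$ is totally bounded for all $n$ and $k$.

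Along a diagonal subsequence, $Y^{N,n}$ converges for every $n$. The limits $X^{(n)}$ are round strings with $\bv(X^{(n)})=\bv^{(n)}$ and $X^{(n-1)}=\mu_{k_n}X^{(n)}$. By Lemmas \ref{lem:simple} and \ref{lem:round},
\[
\lambda(X^{(0)})\leq\lambda(X^{(n)})\leq\sqrt{2a^{(n)}}\to0.\qedhere
\]
\end{proof}

\section{Reversing the recursion}\label{sec:descent}

In this section we show that every fourfold tile comes from the recursion. A string is \emph{tame} if $\bv\neq0$ and every $X_kX_{k+1}$ is an arc.

Our arcs need not have finite length. In place of lengths, we use the fact that a compact set is not congruent to a proper subset of itself. In particular, two congruent prefixes of an arc are equal.

\begin{lemma}\label{lem:border}
If a palindromic arc has prefix $Y$ and suffix $iY$, then $Y$ is trivial.
\end{lemma}
\begin{proof}
The path $\rev(iY)$ is also a prefix, and it is congruent to $Y$. Hence $Y=\rev(iY)$, and the displacement $y$ of $Y$ satisfies $y=iy$. An arc with displacement zero is trivial.
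\end{proof}

\subsection{The string of a tile}
A \emph{vertex} of $T+L$ is a point which lies in at least three tiles. The vertices cut $\partial T$ into finitely many \emph{edges}, each of which is shared with one other tile \cite[Chapter 3]{GS}.

\begin{lemma}\label{lem:string}
Let $T=iT$ be a tile for $L$. There is a tame string $X$ with $\gamma(X)=\partial T$ and $L(X)=L$. The tile has four or six edges, and $X$ is a root exactly when it has four.
\end{lemma}
\begin{proof}
\emph{Step 1: Edges are palindromes.}
The tiling projects to a map on the torus $\C/L$ which has one face and all degrees at least three. By Euler's formula, it has one vertex and two edges, or two vertices and three edges. So $T$ has four or six edges. As the gluing gives a torus with no vertex of degree one or two, opposite edges are paired. (For polyominoes, this is the factorization of \cite{BN}.) The pairing translations generate $L$. They are therefore $\pm\alpha,\pm\beta$ and, in the case of six edges, $\pm(\beta-\alpha)$, for a basis $\alpha,\beta$ of $L$. In particular, two tiles share at most one edge.

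Let $e$ be the edge shared by $T$ and $T+v$. The half-turn $z\mapsto v-z$ preserves the tiling and exchanges these two tiles, so it preserves $e$. An involution of an arc which fixes the endpoints is the identity. Hence the half-turn exchanges the endpoints. This shows that $e$ is a palindrome and that its endpoints sum to $v$.

\emph{Step 2: The vertices interlace with their rotations.}
Multiplication by $i$ is a homeomorphism of $\partial T$ of order four. So there is a parameterization $g:\R/4\Z\to\partial T$ with $g(s+1)=ig(s)$. If $T$ has four edges, insert trivial edges at two opposite vertices. Since $z\mapsto-z$ exchanges opposite edges, the edges are the paths $g[s_k,s_{k+2}]$, $k$ odd, for a nondecreasing sequence with $s_{k+6}=s_k+2$.

Each edge has $s_{k+2}-s_k\leq1$. Otherwise it would have the nontrivial prefix $Y=g[s_k,s_{k+2}-1]$ and the suffix $iY$, contradicting Lemma \ref{lem:border}. For even $k$, define $s_k:=s_{k-3}+1$. Then $s_{k+3}=s_k+1$ for all $k$. For odd $k$,
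\[
s_{k+1}-s_k=1-(s_k-s_{k-2})\geq0,
\]
and shifting $k$ by three gives the same inequality for even $k$.

Set $X_k:=g[s_k,s_{k+1}]$. Each $X_kX_{k+1}$ is an edge or a rotated edge, so it is a palindromic arc. At least two of $v_0,v_2,v_4$ are pairing translations which together generate $L$, and $v_0+v_4=v_2$. Hence $L(X)=L$. Finally, $X$ is a root exactly when one of the six edges is trivial.
\end{proof}

\subsection{A Euclidean algorithm}

\begin{lemma}\label{lem:step}
Every tame string $X$ is equal to $\mu_kY$ for some $k$ and some tame string $Y$.
\end{lemma}
\begin{proof}
Being congruent to a proper subarc is a strict partial order on arcs. Choose $k$ so that $X_k$ is maximal among the three types. Since
\[
X_{k-1}X_k=\rev(X_k)\rev(X_{k-1}),
\]
one of $X_{k-1}$ and $\rev(X_k)$ is a prefix of the other. By maximality, $X_{k-1}$ is a prefix of $\rev(X_k)$. In the same way, $X_{k+1}$ is a suffix of $\rev(X_k)$.

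Suppose this prefix and this suffix overlap in a nontrivial arc $O$. Then $O$ is a prefix of $X_{k+1}$ and a suffix of $X_{k-1}$. As $X_{k+2}=iX_{k-1}$, the palindromic arc $X_{k+1}X_{k+2}$ has prefix $O$ and suffix $iO$. This contradicts Lemma \ref{lem:border}. Hence
\[
\rev(X_k)=X_{k-1}Y_kX_{k+1}
\]
for some arc $Y_k$. Define $Y$ by using $Y_k$ and its rotations for type $k$ and keeping the other two types. We have
\[
X_kX_{k+1}=\rev(X_{k+1})\,\rev(X_{k-1}Y_k)\,X_{k+1}.
\]
The half-turn which reverses this arc exchanges the outer factors, so it reverses the middle one. Thus $X_{k-1}Y_k$ is a palindromic arc. The same argument applied to $X_{k-1}X_k$ shows that $Y_kX_{k+1}$ is one as well. So $Y$ is a string with $X=\mu_kY$, and $\bv(Y)=N_k^{-1}\bv(X)\neq0$.
\end{proof}

A \emph{descent} of a tame string $X$ is a sequence of tame strings $X=X^{(0)},X^{(1)},\dots$ with $X^{(n-1)}=\mu_{k_n}X^{(n)}$, which stops if and when it reaches a root. Descents exist by Lemma \ref{lem:step}.

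\begin{prop}\label{prop:descent}
Every tame string $X$ is admissible and has $\tau(X)\in\cG$. A descent of $X$ is finite if and only if $\tau(X)$ is a tangency point. In an infinite descent, the diameters of the paths $X_k^{(n)}$ tend to zero.
\end{prop}
\begin{proof}
A tame root is admissible and its $\tau$ is a corner of $\Delta$. So if the descent is finite, then $X$ is admissible and $\tau(X)$ is a tangency point. Suppose from now on that the descent is infinite.

\emph{Step 1: The paths shrink.}
Expanding the first $n$ mutations writes $X_0X_1X_2$ as a concatenation of congruent copies of the paths of $X^{(n)}$. Let $m_j^{(n)}\geq1$ be the number of copies of type $j$. At step $n$, the number $m_j$ increases by $m_{k_n}$ for both $j\neq k_n$. By uniform continuity, for each $\varepsilon>0$ a fixed path has a bounded number of nonoverlapping subpaths of diameter at least $\varepsilon$. Hence the diameter of $X_j^{(n)}$ tends to zero whenever $m_j^{(n)}\to\infty$.

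If $k_n$ were eventually constant, the paths of the other two types would be eventually unchanged while their diameters tend to zero. The descent would then reach a root. So at least two types occur infinitely often, and $m_j^{(n)}\to\infty$ for every $j$.

\emph{Step 2: Admissibility.}
By Step 1, $\bv(X^{(n)})\to0$. By \eqref{eq:descartes}, the sequence $b^{(n)}$ is nonincreasing. It tends to zero, so it is nonnegative. Then \eqref{eq:descartes} shows that each sequence $c_k^{(n)}$ is nonincreasing, so it is nonnegative for the same reason. Thus every $X^{(n)}$ is admissible, and $\tau(X)\in N_{k_1}\cdots N_{k_n}\Delta$ for all $n$. Lemma \ref{lem:gasket} gives $\tau(X)\in\cG$.

Finally, every tangency point in $\Delta$ is the image of a corner under some $N_\omega$, so it lies in $\mathbb{Q}(i)$. If $\tau(X)$ were such a point, then all $\bv(X^{(n)})$ would be nonzero vectors in one fixed multiple of $\Z[i]^2$, and they could not tend to zero.
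\end{proof}

The lattice determines the course of the algorithm.

\begin{lemma}\label{lem:rigid}
Let $X$ and $\tilde X$ be tame strings with $L(X)=L(\tilde X)$, and suppose $X$ is not a root. After an even shift of $\tilde X$, they have descents with the same sequence $k_1,k_2,\dots$. If this sequence is infinite, then $X=\tilde X$. If it is finite, the two roots have the same type and displacement.
\end{lemma}
\begin{proof}
\emph{Step 1: Matching the bases.}
Both strings have $a>0$, so $\bv(X)$ and $\bv(\tilde X)$ differ by an element of $\SL_2(\Z)$. We claim that $\tau(X)$ is not a corner of $\Delta$. Granting this, the element stabilizes $\Delta$, so it is a power of $S$. After an even shift, $\bv(X)=\bv(\tilde X)$.

To prove the claim, we show that in any tame string $c_k=0$ forces $X_k$ to be trivial. If $k_n=k$ at some step of a descent, then $c_k\geq a^{(n)}>0$. So if $c_k=0$, neither $X_k$ nor $c_k$ ever changes. In an infinite descent, $X_k$ then has diameter zero. In a finite descent, it is a path of the root with $c_k=0$, so it is trivial. It follows that a tame string is a root if and only if two of its $c_k$ vanish, that is, if and only if its $\tau$ is a corner.

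\emph{Step 2: Matching the descents.}
Let $Z$ be a tame string which is not a root. We show that Lemma \ref{lem:step} holds for $Z$ with any $k$ for which $c_k(Z)$ is largest. Write $Z=\mu_kY$ with $Y$ tame. For $j\neq k$,
\[
c_k(Z)=a(Y)\geq c_j(Y)=c_j(Z).
\]
If equality holds, then $Y$ is a root of type $j$ by Step 1. In that case $Z$ consists of two equal consecutive palindromes and a trivial path, together with their rotations. So $Z$ is also obtained by applying $\mu_j$ to a root of type $k$.

Thus the vector $\bv$ determines both the allowed steps and the time of stopping, and we may use the same steps for $X$ and $\tilde X$. The type and displacement of a root are also determined by its vector.

\emph{Step 3: Infinite descents.}
A mutation adds $d_k$ to $x_k$, and $d_k$ depends only on $\bv$. So $x_k^{(n)}-\tilde x_k^{(n)}$ does not depend on $n$. It tends to zero, so it vanishes. Hence, for every $n$, the paths $X_k$ and $\tilde X_k$ are concatenations of equally many pieces with matching displacements. The diameters of the pieces tend to zero, so $X_k=\tilde X_k$.
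\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gasket}]
Changing the basis of $L$ and applying a similarity changes $\tau$ by an element of $\SL_2(\Z)$, which preserves $\cA$. Hence Proposition \ref{prop:existence} gives the existence statements in (1) and (2). Lemma \ref{lem:string} and Proposition \ref{prop:descent} give the converse in (1). Uniqueness in (3) follows from Lemma \ref{lem:rigid}, and the radius bound then follows from Lemma \ref{lem:round}.

It remains to show that if $\gamma(X)$ is a polygon and $X$ is tame, then $\tau(X)$ lies on a circle. We may assume that the descent is infinite. The polygon has finitely many corners and $m_j^{(n)}\to\infty$, so for large $n$ every $X^{(n)}_j$ is a segment or is trivial. Two nontrivial segments whose product is a palindrome point in the same direction. Since $x_3^{(n)}=ix_0^{(n)}$, some type is trivial, and $X^{(n)}$ is flat. Hence $\tau(X^{(n)})\in\partial\Delta$, and $\tau(X)$ lies on a circle by Lemma \ref{lem:gasket}.
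\end{proof}

\section{Polyomino tilings}\label{sec:polyominoes}

We now study finite descents and prove Theorems \ref{thm:tangency} and \ref{thm:conjecture}.

\subsection{Curved squares}

\begin{lemma}\label{lem:square}
If $W$ is a nontrivial path and $W(iW)$ is an arc, then $W(iW)(-W)(-iW)$ is a simple closed curve.
\end{lemma}
\begin{proof}
Center the curve at $0$ and call its four sides $W_m=i^mW_0$. Consecutive sides meet only at their common corner. In particular, each corner lies on exactly two sides.

Suppose $z\in W_0\cap W_2$. Then $-z\in W_0\cap W_2$, and neither point is a corner. Let $J$ be the subarc of $W_0$ from $z$ to $-z$, and let $\Gamma$ be the closed curve formed by $J$ and $-J$. It contains no corner and lies in $W_0\cup W_2$, so $\Gamma$ and $i\Gamma$ are disjoint. Hence $0\notin\Gamma$, and $\Gamma$ has odd winding number about $0$.

The connected set $i\Gamma$ lies in one component of $\C\setminus\Gamma$. It contains a point of modulus $\max_\Gamma|z|$, so this is the unbounded component. It also contains a point of modulus $\min_\Gamma|z|$, so this component contains $0$. This contradicts the odd winding number. Thus $W_0\cap W_2=\emptyset$, and by rotation $W_1\cap W_3=\emptyset$.
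\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangency}]
Let $X$ be the string of $T$. By Proposition \ref{prop:descent}, $X=\mu_\omega Y$ for a root $Y$. Its nontrivial path $Y_j=W$ is a palindromic arc with displacement $w\neq0$. Let $U$ be obtained by applying $\mu_\omega$ to the root whose $j$-th path is the single step $1$. By Lemmas \ref{lem:round}, \ref{lem:simple}, and \ref{lem:tiling}, a translate of $\gamma(U)$ is the counterclockwise boundary of a polyomino $P$ with $a(U)$ cells.

By \eqref{eq:flat} and Lemma \ref{lem:mutation}, the entries of $\bv(U)$ are coprime Gaussian integers, and $\bv(X)=w\bv(U)$. Therefore
\[
L+iL=w\Z[i].
\]

Consider the substitution which replaces each step $i^m$ of a word by $i^mW$. It commutes with concatenation and with multiplication by $i$. Since $W$ is a palindrome, it also commutes with reversal. So it takes $U$ to $X$. The boundary of $P$ has a left turn, and hence $W(iW)$ is congruent to a subarc of $\partial T$. By Lemmas \ref{lem:square} and \ref{lem:tiling}, the curve $\gamma(Y)$ is counterclockwise and bounds a fourfold tile $Q$ for $w\Z[i]$.

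Send the directed grid edge from $z$ to $z+i^m$ to the copy of $i^mW$ which starts at $z_0+wz$. Here $z_0$ is chosen so that $\partial P$ is sent to $\partial T$. Since $W$ is a palindrome, the opposite edge is sent to the same curve run backwards. Translate $Q$ so that the boundary of the cell with lower left corner $z$ is sent to $\partial Q+wz$. Now $\partial P$ is the sum of the boundaries of its cells. Comparing winding numbers shows that $T$ is the union of the corresponding $a(U)$ translates of $Q$.

If $T$ is a polyomino and $L\subset\Z[i]$, then the vertices of the tiling and their rotations about the center of $T$ lie in $\Z[i]$. So the paths $X_k$ are words in the steps $\pm1,\pm i$. Lemma \ref{lem:step} preserves this property. Hence $W$ is such a word, $z_0\in\Z[i]$, and $Q$ is a polyomino.
\end{proof}

\subsection{Matching lattices to circles}

\begin{lemma}\label{lem:circle}
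Let $X=\mu_\omega Y$, where $Y$ is a root whose displacement is a unit of $\Z[i]$. Then $L(X)=L_C$ for some circle $C\in\cB$.
\end{lemma}
\begin{proof}
\emph{Step 1: Finding a circle.}
Let $G$ be the group generated by $\SL_2(\Z)$ and $N_1$. It contains every $N_k$ and preserves $\cA$. It is closed under transposition because $N_1$ is symmetric. By \eqref{eq:flat}, we have $\bv(X)=\epsilon N(i,1)^T$ for some unit $\epsilon$ and some $N\in G$. Set
\[
M:=\epsilon\begin{bmatrix}0&1\\ i&1\end{bmatrix}N^T.
\]
This matrix has entries in $\Z[i]$, determinant $\pm i$, and bottom row $(v_2,v_0)$.

The map $\tau\mapsto2/(i\tau+1)$ sends $F_0$ and $F_2$ to the vertical lines through $0$ and $2$, and it sends the real line to the unit circle centered at $1$. So it sends $\cA$ to $\cB_0$. Hence
\[
C_0:=2M(\R\cup\{\infty\})\in\cB_0.
\]

\emph{Step 2: Computing its lattice.}
For $s\in\R^2$, write $Ms=(y,z)^T$. The map $s\mapsto z=s_1v_2+s_2v_0$ is a real linear isomorphism onto $\C$. So
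\[
y=\tfrac12(\zeta z+\rho\bar z)
\]
for some constants $\zeta,\rho\in\C$. Evaluating this on the columns of $M$ gives
\[
\pm i=\det M=\tfrac12\rho\,(\bar v_2v_0-\bar v_0v_2)=-i\rho a.
\]
Thus $\rho=\pm1/a$ is real, and $C_0=\{2y/z:z\neq0\}$ is the circle with center $\zeta$ and radius $|\rho|$. Since $M$ is invertible over $\Z[i]$, both $y$ and $z$ lie in $\Z[i]$ if and only if $s\in\Z^2$. That is,
\[
L(X)=\{z\in\Z[i]:y\in\Z[i]\}.
\]
In complex notation, a circle $C$ with center $\xi$ and radius $r$ has $A_Cz=\frac12(rz+\xi\bar z)$. The packing $\cB$ is invariant under conjugation and negation. If $\rho>0$, take $C=\overline{C_0}$, so that $A_Cz=\bar y$. If $\rho<0$, take $C=-\overline{C_0}$, so that $A_Cz=-\bar y$. In both cases $L_C=L(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conjecture}]
Let $T+L$ be the tiling and let $X$ be the string of $T$. The tiling is hexagonal, so $X$ is not a root. The vectors $\bv(X^{(n)})$ in a descent are nonzero and lie in $\Z[i]^2$. By Proposition \ref{prop:descent}, the descent is therefore finite and $\tau(X)$ is a tangency point.

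Use the notation from the proof of Theorem \ref{thm:tangency}. Since $L\subset w\Z[i]$, the regular tiling $Q+w\Z[i]$ refines $T+L$. The refinement is proper: $U$ is not a root, so $P$ has perimeter at least eight and more than one cell. By primitivity, $Q$ is a unit square. Hence $W$ is a single step and $w$ is a unit.

Lemma \ref{lem:circle} gives a circle $C\in\cB$ with $L_C=L$. By Proposition \ref{prop:lps}, the polyomino $T_C$ is a fourfold tile for $L$. Let $\tilde X$ be its string. By Lemma \ref{lem:rigid}, after an even shift, $X$ and $\tilde X$ are obtained by the same mutations from roots of the same type and displacement. By the proof of Theorem \ref{thm:tangency}, each of these roots bounds a polyomino which is a tile for $L+iL=\Z[i]$. Such a polyomino is a unit square, so both roots are the same single step. Therefore $X=\tilde X$, and $T=T_C+v$ for some $v$. Both tiles are polyominoes, so $v\in\Z^2$.
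\end{proof}

\end{document}
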